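\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}\newcommand{\F}{\mathbb{F}}
\newcommand{\bT}{\mathbb{T}}\newcommand{\bW}{\mathbb{W}}\newcommand{\bG}{\mathbb{G}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}\newcommand{\CG}{\mathcal{G}}
\newcommand{\sL}{\mathscr{L}}\newcommand{\sS}{\mathscr{S}}
\newcommand{\ff}{\mathfrak{f}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fP}{\mathfrak{P}}
\newcommand{\bH}{\mathbf{H}}\newcommand{\bx}{\mathbf{x}}\newcommand{\bq}{\mathbf{q}}
\newcommand{\be}{\mathbf{e}}\newcommand{\bc}{\mathbf{c}}
\newcommand{\rH}{\mathrm{H}}\newcommand{\rf}{\mathrm{f}}
\newcommand{\Ch}{\mathrm{Ch}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Aut}{\mathrm{Aut}}
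\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\loc}{\mathrm{loc}}\newcommand{\ord}{\mathrm{ord}}\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\tor}{\mathrm{tor}}\newcommand{\str}{\mathrm{str}}\newcommand{\sep}{\mathrm{sep}}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Main conjectures and $\mu$-invariants at non-split primes]{Anticyclotomic CM Iwasawa theory at non-split primes: integral main conjectures and $\mu$-invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varphi$ be a conjugate symplectic self-dual Hecke character of infinity type $(1,0)$ over an imaginary quadratic field $K$, and let $p$ be ramified or inert in $K$. We prove the integral signed anticyclotomic main conjecture for $\varphi$ with no further condition on $p$, $K$ or $\varphi$. In this generality the equality of Burungale, Kobayashi, Nakamura and Ota must be corrected by an explicit Tamagawa factor. We show that this factor accounts for the whole $\mu$-invariant of the $p$-adic $L$-function, so that the signed Selmer groups always have $\mu$-invariant zero. We also prove a main conjecture for the signed Selmer group of rank one and, for $p\ge5$, an equivariant main conjecture over ring class towers.

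The main step realises anticyclotomic elliptic units as expansions of modular units at supersingular points in characteristic $p$, and separates these expansions by a monodromy argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the signed main conjecture of Burungale, Kobayashi, Nakamura and Ota \cite{BKNO2}. We establish its integral form at every non-split prime, and compute the $\mu$-invariants of its two sides. The principal result is Theorem~\ref{main}. Its main ingredient is Theorem~\ref{mu}, on the local divisibility of elliptic units.

\subsection{Context}
Let $\varphi$ be a conjugate symplectic self-dual Hecke character of infinity type $(1,0)$ over an imaginary quadratic field $K$, for instance that of a CM elliptic curve over $\Q$. If $p$ does not split in $K$, both root numbers occur infinitely often along the anticyclotomic $\Z_p$-extension, and one is led to two Selmer groups. For inert $p$ this theory is due to Rubin \cite{Ru1} and Agboola--Howard \cite{AH}. It depends on a local conjecture of Rubin, proved for $p\geq5$ by Burungale, Kobayashi and Ota \cite{BKO}, who also obtained a signed main conjecture. The local conjecture was then proved for $p=3$ by Yan and Zhu, and for $p=2$ by Burungale and Kezuka \cite{BK}, who apply it to a curve of conductor $27$.

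The ramified case is the subject of \cite{BKNO1,BKNO2}. The main theorem of \cite{BKNO2} (Theorems~1.7 and~5.6 there) is an equality
\begin{equation}\label{old}
\Ch(X_{-\eps})=(\sL_p(\varphi))
\end{equation}
for one of the two signed Selmer groups. It is proved for odd $p\nmid h_K$ after inverting $p$. The integral equality is proved under three more hypotheses: $\varphi$ is residually non-trivial at $p$, it comes from an elliptic curve over an abelian extension of degree prime to $p$, and the Hilbert class field of $K$ does not contain $\mu_p$. For elliptic curves over $\Q$ this leaves out the ramified primes of $\Q(\sqrt{-1})$, $\Q(\sqrt{-2})$ and $\Q(\sqrt{-3})$.

Even when it holds, \eqref{old} does not tell which power of $p$ divides its two sides. At split primes the analogous question was studied by Finis \cite{Fi}, Hida \cite{Hi} and Hsieh \cite{Hs}. Burungale, He, Kobayashi and Ota \cite{BHKO} proved that $\mu=0$ for characters of $\Q$-curves at inert primes $p\nmid6h_K$ of good reduction, using definite Shimura sets and Ratner's theorem. The ramified case is among the problems left open in \cite[\S1.4]{BKNO2}.

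\subsection{Main results}
\subsubsection{Set-up}\label{setup}
Let $K$ be any imaginary quadratic field, $\omega_K$ its quadratic character, and $p$ any prime with a single prime $\fp$ of $K$ above it. Let $\varphi$ be a Hecke character over $K$ of infinity type $(1,0)$ with $\varphi((n))=\omega_K(n)n$ for positive integers $n$ prime to the conductor. Let $\ff$ be the prime-to-$p$ part of the conductor, and $S$ the set of primes dividing $\fp\ff$. Then $\ff=\bar\ff$, and $S$ contains the primes ramified over $\Q$.

Let $\psi:G_K\to\CO^\times$ be the character sending the arithmetic Frobenius at $\mathfrak q$ to $\varphi(\mathfrak q)$. Here $\CO$ is the integer ring of a finite extension of $K_p$, with uniformiser $\varpi$. Let $K_\infty$ be the anticyclotomic $\Z_p$-extension, $\Gamma=\Gal(K_\infty/K)$ and $\Lambda=\CO[\![\Gamma]\!]$. Define $\Psi:G_K\to\Lambda^\times$ by $\Psi(g)=\psi(g)[g]$, and put
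\[
\bT=\Lambda(\Psi^{-1})(1),\quad \bW=\Hom_{\rm cts}(\bT,\mu_{p^\infty}),\quad \sS=\rH^1(G_S,\bT),\quad \bH=\rH^1(K_p,\bT).
\]
For a finite order character $\chi$ of $\Gamma$, let $V_\chi$ be the specialisation of $\bT[1/p]$ at $\chi$. Let $\eps(\varphi\chi)$ be the global root number and $\eps_p(\varphi\chi)$ the root number of $\Ind_{K/\Q}(\varphi\chi)$ at $p$. Put $\Xi^\pm=\{\chi\mid\eps_p(\varphi\chi)=\pm1\}$ and $\eps=\eps(\varphi)/\eps_p(\varphi)$. As in \cite{BKNO2}, let
\[
\bH_\pm=\{x\in\bH\mid \chi(x)\in\rH^1_\rf(K_p,V_\chi)\text{ for all }\chi\in\Xi^\mp\}.
\]
Let $X_\pm$ be the Pontryagin dual of the group of classes in $\rH^1(G_S,\bW)$ which vanish at the primes dividing $\ff$ and are orthogonal to $\bH_\pm$ at $\fp$.

We shall see that the reflexive hulls $\sS^{**}$ and $\bH_\eps^{**}$ are free of rank one, that the elliptic unit class $z$ of \S\ref{units} lies in $\sS^{**}$, and that $\loc_p(z)\in\bH_\eps^{**}$. The $p$-adic $L$-function $\sL_p(\varphi)\in\Lambda$ is the coordinate of $\loc_p(z)$ in a basis of $\bH_\eps^{**}$. Under the hypotheses of \cite{BKNO2} the module $\bH_\eps$ is itself free, and this is their definition.

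\subsubsection{Iwasawa main conjecture and $\mu$-invariants}
\begin{defn}
Put $\mu(\varphi)=\sum_q\mu_q$, where $q\neq p$ runs over the rational primes which are non-split in $K$ and lie below $S$, and
\[
\mu_q=\min_{x\in K_q^\times}\ord_\varpi(\psi_q(x)-1).
\]
\end{defn}
Such local invariants are familiar from \cite{Fi,Hs,BHKO}.

\begin{thm}\label{main}
Let $K$, $p$ and $\varphi$ be as in \S\ref{setup}.
\begin{enumerate}
\item The $\Lambda$-module $X_{-\eps}$ is torsion, and
\[
\varpi^{\mu(\varphi)}\,\Ch(X_{-\eps})=(\sL_p(\varphi))\quad\text{in }\Lambda.
\]
\item The $\Lambda$-module $X_\eps$ has rank one, and
\[
\varpi^{\mu(\varphi)}\,\sL_p(\varphi)\,\Ch(X_{\eps,\tor})=\Ch(\sS^{**}/\Lambda z)^2\quad\text{in }\Lambda.
\]
\item The modules $X_{-\eps}$ and $X_{\eps,\tor}$ are finitely generated over $\CO$. The $\mu$-invariant of $\sL_p(\varphi)$ equals $\mu(\varphi)$.
\end{enumerate}
\end{thm}

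\begin{remark}
Thus \eqref{old} holds in $\Lambda$ if and only if $\mu(\varphi)=0$, which is the case under the integrality hypotheses of \cite{BKNO2}. It fails for many curves over $\Q$. Take $\CO=\CO_{K_p}$. For $x^3+y^3=n$ with $n$ cube-free and $p=3$, the invariant $\mu(\varphi)$ is the number of prime factors $q\equiv2\bmod3$ of $n$. For $y^2=x^3-n^2x$ with $n$ square-free and $p=2$, it is twice the number of prime factors $q\equiv3\bmod 4$ of $n$. Indeed, at such $q$ we have $\psi_q(q)=-q$, and $\psi_q$ has order $3$, respectively $2$, on the units.
\end{remark}

For the curves of \cite[Thm.~1.7]{BKNO2} we obtain the following.
\begin{cor}\label{curves}
Let $\varphi$ be attached to a CM elliptic curve over $\Q$, and let $p\ge5$ be ramified or inert in $K$. Then $\sL_p(\varphi)$ has $\mu$-invariant zero, and $X_{-\eps}$ is a free $\CO$-module whose rank is the $\lambda$-invariant of $\sL_p(\varphi)$.
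\end{cor}

\subsubsection{Tate--Shafarevich groups}
Let $\CO_\chi$ be the integer ring of $\CO[1/p](\chi)$ and $W_\chi=\Hom(\bT\otimes_{\Lambda,\chi}\CO_\chi,\mu_{p^\infty})$. The Tate--Shafarevich group of $\varphi\chi$ is the quotient of the Bloch--Kato Selmer group $\Sel(K,W_\chi)$ by its divisible part.
\begin{cor}\label{sha}
In the setting of Theorem~\ref{main}, the order of the Tate--Shafarevich group of $\varphi\chi$ is bounded as $\chi$ runs over all finite order characters of $\Gamma$, of either sign.
\end{cor}

\subsubsection{Equivariant main conjecture}\label{eqsetup}
Suppose here that $\mu_p\not\subset K_p$, which is automatic for $p\geq5$. Let $F$ be a finite extension of $K_\infty$ contained in the union of the ring class fields of $K$. Its degree may be divisible by $p$. Let $\fg=\bar\fg$ be a multiple of $\ff$ prime to $p$ with $F\subset K(\fg p^\infty)$, and $\Sigma$ the set of primes dividing $\fp\fg$. Define $\bT_F$ and $\bW_F$ over $\Lambda_F=\CO[\![\Gal(F/K)]\!]$ as above, and let $z_F\in\rH^1(G_\Sigma,\bT_F)$ be the elliptic unit class of modulus $\fg p^\infty$.

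By \cite[Thm.~1.3]{BKNO1}, $\rH^1(K_p,\bT_F)$ is the sum of two free signed Lagrangians $\Lambda_Fv_+$ and $\Lambda_Fv_-$. Write $\loc_p(z_F)=\sL_+v_++\sL_-v_-$. Let $\mathfrak X_\pm$ be the dual of the group of classes in $\rH^1(G_\Sigma,\bW_F)$ orthogonal to $v_\pm$ at $\fp$.
\begin{thm}\label{equiv}
For both signs, $\mathrm{Fitt}_{\Lambda_F}(\mathfrak X_\mp)=(\sL_\pm)$.
\end{thm}

\subsection{About the proofs}
Parts (1) and (2) of Theorem~\ref{main} are derived by descent and duality, as in \cite{AH,BKNO2}, from Rubin's two-variable main conjecture \cite{Ru2}. We use the form proved for all $p$ by Johnson-Leung and Kings \cite{JLK}.

The main work is the upper bound for the $\mu$-invariant. Modulo a power of $\varpi$, the class $z$ is a sum of values of a modular unit at CM points of growing $p$-power conductor. These points are quasi-canonical liftings \cite{Gr}. In the spirit of the field of norms, we let them converge to elliptic curves over $\overline\F_p[\![Z]\!]$ with a common $p$-divisible group. The non-isogenous ones turn out to have algebraically independent $j$-invariants. So there is no cancellation between isogeny classes, and the contribution of one class can be read from a $q$-expansion.

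Reducing a $\mu$-invariant to an independence statement is the strategy of Sinnott \cite{Si}. Hida \cite{Hi} carried it out at ordinary CM points, using Serre--Tate coordinates and Chai's rigidity theorem. At supersingular points we use instead the interplay of monodromy with a Hecke correspondence, an idea familiar from Edixhoven's work \cite{Ed}.

\subsection{Vistas}
We do not determine the $\lambda$-invariants. We also leave open an analogue of Theorem~\ref{equiv} when $\mu_p\subset K_p$, where the local cohomology need not be free.

\subsection{Plan}
Section~\ref{s:local} treats the signed local conditions, and Section~\ref{s:indep} the independence theorem. Section~\ref{s:mu} bounds the divisibility of elliptic units. Section~\ref{s:mc} proves Theorem~\ref{main} and Corollary~\ref{sha}, and Section~\ref{s:eq} proves Theorem~\ref{equiv} and Corollary~\ref{curves}.

\subsection*{Conventions}
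We fix $\overline\Q\subset\C$ and $\overline\Q\hookrightarrow\overline\Q_p$. Galois characters are viewed as characters of ideles by the arithmetically normalised Artin map. We write $K_q=K\otimes\Q_q$ and $O_q=\CO_K\otimes\Z_q$, and $\A^p$, $\A_K^p$ for the finite adeles away from $p$. The group $G_S$ is the Galois group of the maximal extension of $K$ unramified outside $S$. For a field $L$, the group $\CO\otimes L^\times$ is formed over $\Z$ and written additively. Put $k=\overline\F_p$.

\section{Signed local conditions}\label{s:local}
This section proves the sign decomposition up to finite index (Proposition~\ref{decomp}). For odd $p$ and $\psi$ residually non-trivial at $\fp$ it is contained in \cite[Thm.~1.3]{BKNO1}; see \cite{BK} for a case with $p=2$. We give a uniform argument, based on Rubin's use of elliptic units in \cite{Ru1}.

\subsection{Local cohomology}
The image in $\Gamma$ of $\A_\Q^\times$ is trivial, and so is that of $K_q^\times$ for non-split $q\ne p$. Hence $\Ind_{K/\Q}\bT$ has determinant $\chi_{\rm cyc}$ and is symplectic self-dual. Shapiro's lemma and the cup product give a symmetric pairing $(\ ,\ ):\bH\times\bH\to\Lambda$.

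\begin{lem}\label{loccoh}\leavevmode
\begin{enumerate}
\item Let $v\in S$. If $v$ lies above a non-split prime $q\neq p$, then $\rH^2(K_v,\bT)\cong\Lambda/\varpi^{\mu_q}$. Otherwise $\rH^2(K_v,\bT)$ is finite.
\item The modules $\bH$ and $\sS$ are torsion-free. For each height one prime $\fP$ of $\Lambda$, the module $\bH_\fP$ is free of rank two and the pairing on it is perfect.
\item We have $(x,x)\in2\Lambda$ for all $x\in\bH$.
\end{enumerate}
\end{lem}
\begin{proof}
By local duality $\rH^2(K_v,\bT)=\Lambda/J_v$, where $J_v$ is generated by the $\Psi(g)-1$ with $g\in G_{K_v}$. This gives the first case of (1). If $v$ is $\fp$ or is split, its decomposition group in $\Gamma$ is open, so $J_v\not\subset\varpi\Lambda$. Also $J_v$ contains a non-zero constant, since $\psi$ is non-trivial on $\Z_p^\times$, respectively on the units at $v$. This proves (1).

The character $\Psi^{-1}\chi_{\rm cyc}$ is the conjugate of $\Psi$ under $\Gal(K/\Q)$. So $\rH^0(K_p,\bT/f)=(\Lambda/f)[J_\fp]=0$ for $f\neq0$, and torsion-freeness follows. The rest of (2) follows from (1), the Euler characteristic formula and local duality over $\Lambda$ \cite[Thm.~5.2.6]{Ne}.

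For (3) let $p=2$; we use a quadratic refinement (cf.~\cite{PR}). The Galois group acts on $\Ind\,\bT/2$ by monomial matrices of determinant one, so it preserves the form $Q(a,b)=ab$. The polarisation of $Q$ is the symplectic form modulo $2$. For a cocycle $x$ we get $Q(x_{gh})=Q(x_g)+Q(x_h)+\langle x_g,gx_h\rangle$. So $x\cup x$ is a coboundary modulo $2$.
\end{proof}

\subsection{Root numbers}
\begin{lem}\label{roots}
We have $\eps(\varphi\chi)=\eps\cdot\eps_p(\varphi\chi)$, and both sets $\Xi^\pm$ are infinite.
\end{lem}
\begin{proof}
The local root numbers away from $p$ do not depend on $\chi$. Indeed $\chi$ is trivial at the non-split places, and at a split prime $q=v\bar v$ the root number is $\varphi_v\chi_v(-1)=\varphi_v(-1)$.

Fix a non-trivial additive character $e$ of $\Q_p$, and choose $b_\chi\in K_p$ with $\chi_p(\exp x)=e(\mathrm{Tr}\,b_\chi x)$ for $x\in p^2O_p$. The root number of $\chi_p$ for $e\circ\mathrm{Tr}$ is $\chi_p(\sqrt{d_K})$ by \cite[Thm.~3]{FQ}, and this is $1$ as $\Gamma$ is torsion-free. For $\chi$ of large order, Deligne's formula for highly ramified twists \cite[Lem.~4.16]{De} therefore gives $\eps_p(\varphi\chi)=C\varphi_p^{u}(b_\chi)^{-1}$. Here $\varphi^u$ is the unitary normalisation and $C$ does not depend on $\chi$. Fix an integer $a\neq0$ with $\omega_{K,p}(a)=-1$. We may take $b_{\chi^a}=ab_\chi$, so $\eps_p(\varphi\chi^a)=-\eps_p(\varphi\chi)$ for $\chi$ of large order.
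\end{proof}

\subsection{Elliptic units}\label{units}
Let $c>1$ be an integer prime to $6p\ff$. For an elliptic curve $E$ over any base, let ${}_c\theta_E$ be Kato's function with divisor $c^2(0)-E[c]$. It commutes with base change, and with norms along isogenies of degree prime to $c$ \cite[Prop.~1.3]{Ka}. The elements ${}_c\theta_{\C/\ff p^n}(1)^{-1}\in K(\ff p^n)^\times$, for $n\ge2$, are norm compatible $p$-units \cite[\S15.5]{Ka}. Twisting by $\psi^{-1}$ and corestricting, we obtain ${}_cz\in\sS$. Let $\sigma_c$ be the Artin symbol of $(c)$, and put
\[
\kappa_c=c^2-\Psi(\sigma_c)=c^2-\omega_K(c)c\neq0,\qquad z=\kappa_c^{-1}\,{}_cz\in\sS[1/p].
\]
The class $z$ is independent of $c$. Kato's reciprocity law \cite[Prop.~15.9]{Ka} shows that
\begin{equation}\label{erl}
\chi(\loc_p({}_cz))\in\rH^1_\rf(K_p,V_\chi)\iff L(\varphi\chi,1)=0.
\end{equation}
By Lemma~\ref{roots} and the functional equation, $\loc_p({}_cz)\in\bH_\eps$.

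\subsection{The decomposition}
\begin{prop}\label{decomp}
The submodules $\bH_\pm$ are isotropic of rank one, and $\bH/\bH_\pm$ is torsion-free. The sum $\bH_++\bH_-$ is direct and of finite index in $\bH$.
\end{prop}
\begin{proof}
Each $\rH^1_\rf(K_p,V_\chi)$ is an isotropic line and $\Xi^\mp$ is infinite. So $\bH_\pm$ is isotropic, and has rank at most one. We claim:
\begin{equation}\label{claim}
\text{for each $\chi\in\Xi^\pm$ there is $y\in\bH_\pm$ with $\chi(y)\notin\rH^1_\rf(K_p,V_\chi)$.}
\end{equation}
Let $\nu$ be a quadratic Dirichlet character which is trivial locally at the primes below $S$. Twisting by $\nu$ multiplies $\eps(\varphi\chi)$ by $\nu(-1)$, so one such twist has root number $+1$. By \cite[Thm.~B]{FH}, one such twist then has non-zero central value. The character $\varphi'=\varphi\cdot(\nu\circ N_{K/\Q})$ has the same $\bH$, $\Xi^\pm$ and $\bH_\pm$ as $\varphi$. Since $\eps(\varphi'\chi)=1$, its sign $\eps$ is $\pm$. By \eqref{erl}, its elliptic unit provides $y$.

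Let $\bH'_\pm$ be the saturation of $\bH_\pm$ in $\bH$. It has rank one by \eqref{claim}, and $\chi(\bH'_\pm)\subset\rH^1_\rf$ for all but finitely many $\chi\in\Xi^\mp$. So \eqref{claim} gives $\bH'_+\neq\bH'_-$.

Let $\fP$ have height one and let $x$ generate $\bH'_{+,\fP}$. Choose $x'\in\bH_\fP$ with $(x,x')=1$. By Lemma~\ref{loccoh}(3), $x$ and $x'-\frac12(x',x')x$ form a basis of isotropic vectors of $\bH_\fP$. They span its only isotropic lines, so $\bH_\fP=\bH'_{+,\fP}\oplus\bH'_{-,\fP}$.

Now take $\fP=\ker\chi$ with $\chi\in\Xi^\pm$. Then $\bH'_+$ and $\bH'_-$ span the two isotropic lines of $\rH^1(K_p,V_\chi)=\bH_\fP/\fP$. One of these is $\rH^1_\rf$, and by \eqref{claim} it is the one spanned by $\bH'_\mp$. Hence $\bH'_\mp=\bH_\mp$.
\end{proof}

\section{Independence at supersingular points}\label{s:indep}
This section takes place in characteristic $p$. Its main result is Proposition~\ref{mult}.

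\subsection{Algebraic independence}
\begin{prop}\label{indep}
Let $E_1,\dots,E_r$ be pairwise non-isogenous elliptic curves over an algebraically closed field $\overline\Omega\supset k$, with invariants $j_i\notin k$. Let $\ell\neq p$ be a prime and $\tau\in\Aut(\overline\Omega/k)$. Suppose that there are isogenies $f_i:E_i^\tau\to E_i$ of $\ell$-power degree such that the two eigenvalues of $v\mapsto f_i(\tau v)$ on $V_\ell E_i$ have distinct valuations. Then $j_1,\dots,j_r$ are algebraically independent over $k$.
\end{prop}
\begin{proof}
Consider tuples $(\rho,g_1,\dots,g_r)$, where $\rho\in\Aut(\overline\Omega/k)$ and $g_i\in\Hom(E_i^\rho,E_i)[1/\ell]$ is invertible. They form a group, which acts on $V_\ell E_i$ by $v\mapsto g_i(\rho v)$. Let $G\subset\prod_i\mathrm{GL}(V_\ell E_i)$ be its image.

Let $F_0$ be a finitely generated field of definition of all the $E_i$. Then $G$ contains the image $G_0$ of $\Gal(F_0^\sep/F_0k)$. We recall why $G_0$ is open in $\prod_i\SL(V_\ell E_i)$. Its Lie algebra surjects onto each factor $\mathfrak{sl}_2$, by Igusa \cite{Ig}. If it is not the full product, Goursat's lemma gives $i\neq i'$ such that, after enlarging $F_0$, the space $\Hom_{G_0}(V_\ell E_i,V_\ell E_{i'})$ is a line. Comparing determinants, $\Gal(F_0^\sep/F_0)$ acts on this line through $\pm1$. Tate's isogeny theorem over finitely generated fields, due to Zarhin and Mori \cite[Ch.~XII]{MB}, then makes $E_i$ and $E_{i'}$ isogenous. This is excluded.

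The element $(\tau,f_1,\dots,f_r)$ is diagonal in suitable bases. Conjugation by its powers moves any upper or lower unipotent element of any one factor into $G_0$. Hence $G\supset\prod_i\SL(V_\ell E_i)$.

For $n\geq1$, choose a tuple $(\rho_n,g_1,\dots,g_r)$ with image $(\mathrm{diag}(\ell^n,\ell^{-n}),1,\dots,1)$. For $i\geq2$ the map $g_i$ is an isomorphism, so $\rho_n$ fixes $j_i$. The curve $E_1^{\rho_n}$ is related to $E_1$ by a cyclic isogeny of degree $\ell^{2n}$. Since $\mathrm{End}(E_1)=\Z$, the elements $\rho_n(j_1)$ are distinct. So $j_1$ is transcendental over $k(j_2,\dots,j_r)$, and likewise for the other indices.
\end{proof}

\subsection{A deformation ring}\label{defring}
Fix $s\ge2$ and a one-dimensional formal group $\bG$ of height two over $k$. Let $\CG$ be its universal deformation over $A=W(k)[\![\mathsf u]\!]$, with coordinate $Z$. Modulo $p$, the series $[p](Z)$ is a power series in $Z^p$, and we may take $\mathsf u$ to be its coefficient of $Z^p$. Put $Y=[p^{s-1}](Z)$. In $k[\![\mathsf u,Z]\!]$ we have
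\begin{equation}\label{hasse}
[p^s](Z)=Y^p\,\mathsf h,\qquad \mathsf h\equiv\mathsf u\bmod Y^p.
\end{equation}
Put $R=k[\![\mathsf u,Z]\!]/(\mathsf h)=k[\![Z]\!]$, and let $\Omega$ be a separable closure of $k(\!(Z)\!)$. Let $P\in\CG[p^s](R)$ be the point with coordinate $Z$.

A \emph{model} is an elliptic curve $\CE$ over $R$ with an isomorphism $\CG_R\cong\widehat\CE$. We denote by $\Omega(\CE)$ the algebraic closure of $k(j(\CE))$ in $\Omega$.

\begin{lem}\label{deriv}\leavevmode
\begin{enumerate}
\item The point $P$ has exact order $p^s$ and is not divisible by $p$ over $\Omega$. For every model $\CE$ we have $j(\CE)\notin k$ and $\Omega(\CE)=k(j(\CE))^\sep(P)$.
\item There is a derivation $\partial$ of $\Omega$ with kernel $\Omega^p$ which preserves $\Omega(\CE)$ for every model $\CE$. If $\tau_0\in\Aut(\Omega/k)$ preserves the isomorphism class of $(\CG[p^\infty]_\Omega,P)$, then $\tau_0^{p-1}$ commutes with $\partial$.
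\end{enumerate}
\end{lem}
\begin{proof}
If $Y=0$ in $R$, then $\mathsf u=0$ in $R$, and so $Y=[p^{s-1}]_{\bG}(Z)\ne0$. This contradiction shows that $P$ has exact order $p^s$. A model thus has ordinary generic fibre and supersingular special fibre, so $j(\CE)\notin k$. The scheme $[p]^{-1}(P)$ is the spectrum of the discrete valuation ring $R[\![Z']\!]/([p](Z')-Z)$. Its fraction field is inseparable over $k(\!(Z)\!)$, since the equation involves only $Z'^p$. So it has no $\Omega$-point.

Over $\Omega$, the scheme $[p]^{-1}(P)$ is a union of $p$ torsors under $\CG[p]^0_\Omega\cong\mu_p$. They are permuted transitively by translation by multiples of $p^{s-1}P$. So they define a non-trivial class $Q\in\Omega^\times/\Omega^{\times p}$, canonical up to raising to a power prime to $p$.

For a model $\CE$, the pair $(\CE_\Omega,P)$ descends to the separably closed field $L=k(j(\CE))^\sep(P)$. So $Q$ has a representative in $L$. Since $[L:L^p]\le p$, we have $L=L^p(Q)$, and any non-trivial algebraic extension of $L$ contains $Q^{1/p}$. Hence $\Omega(\CE)=L$, which proves (1).

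Likewise $\Omega=\Omega^p(Q)$. Let $\partial$ be the derivation with $\partial Q=Q$. It has kernel $\Omega^p$, depends only on the class of $Q$, and preserves $L$. It is canonical up to $\F_p^\times$, which gives the last assertion.
\end{proof}

\subsection{Multiplicative independence}
\begin{prop}\label{mult}
Let $\CE_1,\dots,\CE_r$ be models and $\Omega_i=\Omega(\CE_i)$. Let $\tau\in\Aut(\Omega/k)$ commute with $\partial$, and suppose that the hypotheses of Proposition~\ref{indep} hold over $\overline\Omega$. If $u_i\in\CO\otimes\Omega_i^\times$ satisfy $\sum_iu_i\in\varpi^m(\CO\otimes\Omega^\times)$, then
\[
(\tau-1)^mu_i\in\varpi^m(\CO\otimes\Omega_i^\times)\quad\text{for every }i.
\]
\end{prop}
\begin{proof}
Note that $\tau$ preserves each $\Omega_i$, as $\CE_i^\tau$ is isogenous to $\CE_i$. We use induction on $m$, and let $m\geq1$. The map $f\mapsto\partial f/f$ induces a $\tau$-equivariant map $\delta:\CO\otimes\Omega^\times\to(\CO/\varpi)\otimes_{\F_p}\Omega$. Its kernel on $\CO\otimes\Omega_i^\times$ is $\varpi(\CO\otimes\Omega_i^\times)$, because $\Omega_i\cap\Omega^p=\Omega_i^p$.

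We have $\sum_i\delta(u_i)=0$, with $\delta(u_i)\in(\CO/\varpi)\otimes\Omega_i$. By Proposition~\ref{indep}, each $\Omega_i$ meets the compositum of the others in $k$. So $\delta(u_i)\in(\CO/\varpi)\otimes k$, and $(\tau-1)u_i=\varpi u_i'$ with $u'_i\in\CO\otimes\Omega_i^\times$. Since $\Omega^\times$ has no $p$-torsion, $\CO\otimes\Omega^\times$ has no $\varpi$-torsion. Thus $\varpi^{m-1}$ divides $\sum_iu'_i$, and the induction hypothesis applies to the $u'_i$.
\end{proof}

\section{The $\mu$-invariant of elliptic units}\label{s:mu}
This section is devoted to the following result.
\begin{thm}\label{mu}
Put $m=\ord_\varpi(\kappa_c)+\mu(\varphi)+1$. Then $\loc_p({}_cz)\notin\varpi^m\bH^{**}$. In particular $\loc_p(z)\neq0$.
\end{thm}
We suppose throughout the section that $\loc_p({}_cz)\in\varpi^m\bH^{**}$, and derive a contradiction.

\subsection{Set-up}
Fix $s\geq2$ such that $\psi\equiv1\bmod\varpi^m$ on $1+p^sO_p$. Fix a split prime $\ell=\mathfrak l\bar{\mathfrak l}$ coprime to $cp\ff$. Choose a positive power of $\mathfrak l$ which has a generator $\alpha_0\equiv1\bmod\ff p^s$, and whose Artin symbol acts trivially on the finite group $\bH^{**}/\bH$. Put $\alpha=\alpha_0^{p-1}$. Let $\alpha_\ell$ be the idele equal to $\alpha$ in $K_\ell$ and to $1$ elsewhere. Then
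\begin{equation}\label{start}
\psi(\alpha_\ell)\equiv1\bmod\varpi^m,\qquad([\alpha_\ell]^{-1}-1)\,\loc_p({}_cz)\in\varpi^m\bH.
\end{equation}

\subsubsection{Class fields}
Put $\hat\ff=\ff\otimes\widehat\Z^p$. Let $U^p\subset\A_K^{p,\times}$ be the group of unit ideles congruent to $1$ modulo $\hat\ff$. For $n\geq s$ put $M_n=p^s\Z_p+p^nO_p$, and put $M_\infty=p^s\Z_p$. For $n\le\infty$, let $F_n$ be the class field of $U_n=U^p\times(1+M_n)$. Then $K^\times\cap U_n=1$, and $\psi\bmod\varpi^m$ factors through $\Gal(F_n/K)$. The field $F_\infty$ contains $K_\infty$, and $\Delta=\Gal(F_\infty/K_\infty)$ is finite.

Put $B=\A_K^{p,\times}\times\Z_p^\times$. Let $\Delta_0\subset\Delta$ be the subgroup of elements represented by ideles in $B$. Fix ideles $t_1=1,t_2,\dots,t_r$ representing $\Delta/\Delta_0$.

An idele $h\in B$ has trivial image in $\Gamma$ if and only if its ideal $\mathfrak h$ equals $\bar{\mathfrak h}$. The condition is sufficient since conjugation acts on $\Gamma$ by $-1$. Conversely, let $h$ have trivial image and write $\mathfrak h^{h_K}=(b)$. Then $b$ lies in the kernel of $O_p^\times\to\Gamma$, which contains $\Z_p^\times$ with finite index. So a power of $b$ is rational, and $\mathfrak h=\bar{\mathfrak h}$.

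Since $K^\times\cap B=\Z_{(p)}^\times$, it follows that $\Delta_0$ is in bijection with $B_0/\{\pm1\}U_\infty$, where
\[
B_0=\Z_p^\times\times\prod_{q\neq p}B_q,\qquad B_q=\begin{cases}O_q^\times&(q\text{ split}),\\ O_q\smallsetminus qO_q&(q\text{ non-split}).\end{cases}
\]
Fix a set $\mathcal R\subset B_0$ of representatives of $\Delta_0$.

\subsubsection{Modular units}
A \emph{triple} over a $\Z_{(p)}$-scheme is $x=(E,\eta,P)$, where $E$ is an elliptic curve, $\eta:\A_K^p\cong V^pE$ is an $\A^p$-linear trivialisation of the rational prime-to-$p$ Tate module, and $P\in E[p^s]$. Triples are taken up to prime-to-$p$ isogeny. The group $B$ acts on them by $hx=(E,\eta\circ h^p,h_pP)$. Each triple has a normalised representative, with $\eta(\hat\ff)=T^pE$. For this representative, $\eta(1)$ defines a torsion point. Over a field, and for $P$ of exact order $p^s$, put
\[
\vartheta(x)={}_c\theta_E(\eta(1)+P),\qquad u(x)=\sum_{h\in\mathcal R}\psi(h)\otimes\vartheta(hx).
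\]
Note that $\vartheta(hx)=\vartheta(x)$ for $h\in U_\infty$. For a function $f$ of triples, put $\nabla f(x)=f(\alpha_\ell x)-f(x)$.

\subsection{CM points}
For a finite idele $t$ of $K$, let $E_t=\C/(K\cap t(\hat\ff\times O_p))$, viewed over $\overline\Q$. Let $\eta_t:\A_K^p\to V^pE_t=\A_K^p$ be multiplication by $t^p$, and let $Q_{t,n}$ be the point $p^{-n}t_p$ of $E_t[p^\infty]=K_p/t_pO_p$. Writing $\pi$ for the quotient map, put
\[
x_n(t)=\bigl(E_t/\langle p^sQ_{t,n}\rangle,\ \pi\circ p^{-n}\eta_t,\ \pi(Q_{t,n})\bigr)\qquad(n\geq s).
\]
After scaling by $p^n$, this is the curve $\C/(K\cap t(\hat\ff\times M_n))$, and $\eta(1)+P$ is the class of $t$. We have $x_n(ht)=hx_n(t)$ for $h\in B$. By the main theorem of complex multiplication \cite[Thm.~5.4]{Sh}, the Artin symbol of $t'$ carries $x_n(t)$ to $x_n(t'^{-1}t)$. In particular $\vartheta(x_n(t))\in F_n$.

Let $\breve K$ be the completed maximal unramified extension of $K_p$. Let $L_n\supset F_n$ be the Lubin--Tate extension of $\breve K$ with Galois group $O_p^\times/(1+M_n)$.

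\begin{lem}\label{char0}
For every finite idele $t$ and all large $n$,
\[
\sum_{i=1}^r\psi(t_i)\,\nabla u(x_n(tt_i))\in\varpi^m(\CO\otimes L_n^\times).
\]
\end{lem}
\begin{proof}
Consider the isogeny $\C/\ff p^n\to\C/(K\cap(\hat\ff\times M_n))$. Its fibre above $1$ is a free orbit of $(1+M_n)/(1+p^nO_p)=\Gal(K(\ff p^n)/F_n)$. So $\vartheta(x_n(1))$ is the norm to $F_n$ of ${}_c\theta_{\C/\ff p^n}(1)$. The image of $-{}_cz$ in $\rH^1(F_n\cap K_\infty,(\CO/\varpi^m)(\psi^{-1})(1))$ is therefore the corestriction of the Kummer class of $\vartheta(x_n(1))$.

For large $n$ we have $\Gal(F_n/F_n\cap K_\infty)=\Delta$. The restriction of this image to $F_n$ is then
\[
\sum_{\sigma\in\Delta}\psi(\sigma)^{-1}\otimes\sigma\vartheta(x_n(1))=\sum_i\psi(t_i)\,u(x_n(t_i))\in(\CO/\varpi^m)\otimes F_n^\times.
\]
The element $[t]^{-1}\in\Lambda$ sends it to $\psi(t)\sum_i\psi(t_i)u(x_n(tt_i))$. Now apply $[t]^{-1}$ to \eqref{start} and restrict to $L_n$.
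\end{proof}

\subsection{Passage to characteristic $p$}
Let $\CF$ be the Lubin--Tate formal $O_p$-module over $\CO_{\breve K}$, and $(Q_n)_n$ an $O_p$-generator of its $p$-adic Tate module. We apply \S\ref{defring} to the special fibre $\bG$ of $\CF$.

The curve $E_t$ has good reduction over a finite extension of $\breve K$. Over the integers of this extension, there is a unique $O_p$-linear isomorphism $\iota_t:\CF\to\widehat E_t$ with $\iota_t(Q_n)=Q_{t,n}$ for all $n$. By the Serre--Tate theorem, the reduction $(\bar E_t,\bar\iota_t)$ deforms to an elliptic curve $\CE_t$ over $A$ with formal group $\CG$. The reduction of $\eta_t$ lifts uniquely to $\CE_t$. We obtain a model, and a triple
\[
\bx(t)=(\CE_t,\eta_t,P)\quad\text{over }R.
\]
We have $\bx(bt)=\bx(t)$ for $b\in K^\times$. We also have $\bx(ht)=h\bx(t)$ for $h\in B$, since the action of $\Z_p^\times$ on $\bG$ lifts to $\CG$.

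\begin{lem}\label{charp}
For every finite idele $t$,
\[
\sum_{i=1}^r\psi(t_i)\,\nabla u(\bx(tt_i))\in\varpi^m(\CO\otimes k(\!(Z)\!)^\times).
\]
\end{lem}
\begin{proof}
Let $n=s+2a$, where $a\geq0$ and $p^{a+s}\equiv1\bmod\ff$. There are infinitely many such $n$. The cyclic group $C_n=\langle p^sQ_n\rangle$ has order $p^{2a}$ and is Galois stable over $L_n$. So the quotient $\pi:\CF\to\CF_n=\CF/C_n$, given by $\pi(Z)=\prod_{w\in C_n}(Z+_\CF w)$, is defined over $\CO_{L_n}$. The reduction of $\pi$ has kernel $\bG[p^a]$, the only subgroup of $\bG$ of order $p^{2a}$. Identify $\bar\CF_n$ with $\bG$ so that $\bar\pi=p^a$. The pair $(\CF_n,\pi(Q_n))$ is then classified by a homomorphism $y_n:A[\![Z]\!]\to\CO_{L_n}$.

The element $\pi(Q_n)$ is the norm to $L_n$ of the uniformiser $Q_n$ of $\breve K(Q_n)$. So $y_n(Z)$ is a uniformiser of $L_n$. Likewise $\pi(p^{s-1}Q_n)$ is a product of $p^{2a}$ primitive $p^{n-s+1}$-torsion points. So $y_n(Y)$ has valuation $p^{2s-2}$ in $L_n$. Put $N_n=e(L_n/\Q_p)-p^{2s-1}$, which tends to infinity. By \eqref{hasse}, $y_n(\mathsf h)$ has valuation at least $N_n$. For large $n$, the map $y_n$ thus induces an isomorphism
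\begin{equation}\label{close}
R/(Z^{N_n})\cong\CO_{L_n}/\mathfrak m_{L_n}^{N_n}.
\end{equation}

Put $\mathcal M=Z^\Z\cdot A[\![Z]\!]^\times$. Let $f\in\mathcal M$ be such that $y_n(f)$ is a $p^e$-th power for infinitely many $n$. Then the exponent of $Z$ in $f$ is divisible by $p^e$. By \eqref{close}, the image in $R$ of the unit part of $f$ is a power series in $Z^{p^e}$. So $f$ is a $p^e$-th power in $k(\!(Z)\!)$. Since $\CO/\varpi^m$ is a sum of cyclic $p$-groups, the same implication holds for divisibility by $\varpi^m$ of elements of $\CO\otimes\mathcal M$.

For an idele $t'$, consider the power series $\Theta_{t'}={}_c\theta_{\CE_{t'}}(\eta_{t'}(1)+Z)$. It lies in $\mathcal M$, because the section $\eta_{t'}(1)$ is either zero or disjoint from $\CE_{t'}[c]$. Its image in $k(\!(Z)\!)$ is $\vartheta(\bx(t'))$. The curve $E_{t'}/\iota_{t'}(C_n)$ has special fibre $\bar E_{t'}/\bar E_{t'}[p^a]=\bar E_{t'}$ and formal group $\CF_n$. By the Serre--Tate theorem, $x_n(t')$ is the pullback of $(\CE_{t'},p^{a-n}\eta_{t'},Z)$ along $y_n$. As $p^{a-n}\in U^p$, we get $y_n(\Theta_{t'})=\vartheta(x_n(t'))$. The lemma now follows from Lemma~\ref{char0}.
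\end{proof}

\subsection{Separation of isogeny classes}
\begin{lem}\label{noniso}
The curves $\CE_{tt_1},\dots,\CE_{tt_r}$ are pairwise non-isogenous over $\overline\Omega$.
\end{lem}
\begin{proof}
An isogeny $f:\CE_{t'}\to\CE_{t''}$ over $\overline\Omega$ extends over the integers $R'$ of a finite extension of $k(\!(Z)\!)$. It induces a non-zero endomorphism $\hat f$ of $\CG_{R'}$. The $p$-power torsion points of $\CG$ over $\overline\Omega$ form a group $\Q_p/\Z_p$, on which $\hat f$ acts by some $a\in\Z_p$. The power series $\hat f-_\CG[a]$ has infinitely many zeros, so $\hat f=[a]$.

Compose $\bar f$ with the reduction of the quasi-isogeny $E_{t''}\to E_{t'}$ induced by the identity of $\C$. We get an element of $\mathrm{End}(\bar E_{t'})\otimes\Q$ which acts on the formal group by $at''_p/t'_p\in K_p$. It commutes with $K$, so it lies in $K$. Thus $t''/t'\in K^\times B$. For $t'=tt_i$ and $t''=tt_{i'}$ this forces $i=i'$.
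\end{proof}

\begin{prop}\label{single}
For every finite idele $t$ we have $\nabla^{m+1}u(\bx(t))\in\varpi^m(\CO\otimes\Omega(\CE_t)^\times)$.
\end{prop}
\begin{proof}
The ring $A[\![Z]\!]$ classifies deformations of $\bG$ together with a point. Changing the identification of the special fibre by $g\in O_p^\times\subset\Aut(\bG)$ gives an automorphism $\tau_g$ of this ring. It preserves the ideals $([p^i](Z))$, and so acts on $R$ by \eqref{hasse}. It preserves the isomorphism class of $(\CG,P)$, and we normalise it so that it carries each $\bx(t')$ to $\bx(gt')$.

Take for $g$ the image of $\alpha_0^{-1}$ in $O_p^\times$. Extend $\tau_g$ to an automorphism $\tau_0$ of $\Omega$, and put $\tau=\tau_0^{p-1}$. It commutes with $\partial$ by Lemma~\ref{deriv}. Since $\bx(\alpha t')=\bx(t')$, we have
\[
\bx(t')^\tau=(\CE_{t'},\eta_{t'}\circ\alpha,P)\quad\text{for all }t'.
\]
As $\alpha\hat\ff$ has $\ell$-power index in $\hat\ff$, this identification is an isogeny $f:\CE_{t'}^\tau\to\CE_{t'}$ of $\ell$-power degree. Under $\eta_{t'}$, the map $v\mapsto f(\tau v)$ is multiplication by $\alpha$ on $K_\ell$. Its eigenvalues have distinct valuations. By Lemma~\ref{noniso}, Proposition~\ref{mult} therefore applies to the relation of Lemma~\ref{charp}.

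The image of $\alpha$ in $\A_K^{p,\times}$ lies in $\alpha_\ell U^p$, so $\tau-1$ acts as $\nabla$ on the values of $u$. The term $i=1$ gives the assertion.
\end{proof}

\subsection{The Tate curve}
Put $\Omega'=k(\!(\bq)\!)^\sep$, and fix compatible powers $\bq^x\in\Omega'$ for $x\in\Z_{(p)}$. Fix an isomorphism $\be=\prod_q\be_q:\A^p/\widehat\Z^p\to k^\times$. We identify $k^\times$ with its Teichm\"uller lift.

Let $(e_1,e_2)$ be any $\A^p$-basis of $\A_K^p$, and $\mathfrak e=\widehat\Z^pe_1+\widehat\Z^pe_2$. Note that $\Z_{(p)}/p^s\Z=\A^p/\widehat\Z^p\times\Z_p/p^s\Z_p$. So there is a triple $x'=(E',\eta',P')$ over $\Omega'$, where $E'$ is the Tate curve with parameter $\bq^{p^s}$, such that $\eta'(\mathfrak e)=T^pE'$ and
\[
\eta'(xe_1+ye_2)+xP'=\bq^x\be(y)\qquad(x\in\Z_{(p)},\ y\in\A^p).
\]

\begin{lem}\label{tate}
For every basis $(e_1,e_2)$ we have $\nabla^{m+1}u(x')\in\varpi^m(\CO\otimes\Omega'^\times)$.
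\end{lem}
\begin{proof}
For a triple $x$ over an extension of $k$, the Weil pairing pulls back to a non-degenerate alternating form $w(x)$ on $\A_K^p$, well defined up to positive elements of $\Z_{(p)}^\times$. Such forms are a torsor under $\A^{p,\times}$. An element $h\in\A_K^{p,\times}$ multiplies $w(x)$ by its norm $N(h)$, and twisting by the absolute Frobenius multiplies it by $p$.

We have $\A^{p,\times}=\Q_{>0}\cdot N(\A_K^{p,\times})$. Indeed, since $p$ does not split, any $d\in\A^{p,\times}$ extends to an idele in the kernel $\Q^\times N(\A_K^\times)$ of $\omega_K$, with component $1$ at infinity. So for a suitable $t\in\A_K^{p,\times}$, some Frobenius twist of $\bx(t)$ has the same form $w$ as $x'$.

We use Igusa's irreducibility theorem (\cite{Ig}, \cite[Cor.~12.6.2]{KM}). It says that, for $j$ transcendental, $\Aut(\overline{k(j)}/k(j))$ acts transitively on the normalised triples with invariant $j$, with $P$ of exact order $p^s$, and with given $w$. Let $j$ and $j'$ be the invariants of the normalised representatives of $\bx(t)$ and $x'$. We obtain an isomorphism $\overline{k(j)}\to\overline{k(j')}$ which maps $k$ onto $k$ and carries $\bx(t)$ to $x'$. By Lemma~\ref{deriv}(1), it maps $\Omega(\CE_t)$ onto $k(j')^\sep(P')\subset\Omega'$. Now apply Proposition~\ref{single}.
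\end{proof}

The values of $\vartheta$ occurring in $\nabla^{m+1}u(x')$ lie in $k(\!(\bq^{1/N})\!)$ for some $N$ prime to $p$, which we take sufficiently divisible. The divisibility in Lemma~\ref{tate} holds over this field, since $\Omega'$ is separable over it.

The Artin--Hasse exponential gives $1+Tk[\![T]\!]\cong\prod_{p\nmid i}W(k)$ \cite[Ch.~V, no.~16]{Se}. For $p\nmid b$, the element $1-\zeta T^b$ has component $-\zeta^d/d$ at $i=bd$, and zero at the other indices. Take $T=\bq^{1/N}$ and the negative of the component at $i=N$. This gives a continuous homomorphism $\bc:k(\!(\bq^{1/N})\!)^\times\to W(k)$ which kills monomials and satisfies
\begin{equation}\label{coef}
\bc(1-\bq^x\zeta)=\begin{cases}x\,\zeta^{1/x}&(1/x\in\Z),\\0&(\text{otherwise})\end{cases}
\end{equation}
for $\zeta\in k^\times$ and positive $x\in N^{-1}\Z$ prime to $p$. We extend $\bc$ linearly over $\CO$, with values in the compositum $\CO\cdot W(k)$, which still has uniformiser $\varpi$.

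Define functions $\Phi_q$ on $K_q$, for $q\neq p$, by
\[
\Phi_q=\psi_q\mathbf 1_{B_q}\ \ (q\text{ below }S),\qquad\Phi_\ell=\sum_{i=0}^{m+1}(-1)^{m+1-i}\binom{m+1}{i}\mathbf 1_{\alpha^iO_\ell},\qquad\Phi_q=\mathbf 1_{O_q}\ \ (\text{otherwise}).
\]
Normalise Haar measures so that $\Z_q$ has volume one, and put
\[
I_q(e_1,e_2)=\sum_{j\in\Z}\psi_q(q)^{-j}\int_{\Q_q}\Phi_q(q^j(e_1+ye_2))\,\be_q(y)\,dy.
\]
This is a finite sum. It is a local Whittaker integral of the kind studied in \cite{Hs}.

\begin{lem}\label{euler}
Suppose that $(e_1,e_2)$ is a $\Z_q$-basis of $O_q$ for all $q\neq\ell$ not below $S$. Then
\[
\bc(\nabla^{m+1}u(x'))\equiv\kappa_c\prod_{q\neq p}I_q(e_1,e_2)\bmod\varpi^m.
\]
\end{lem}
\begin{proof}
For a Schwartz function $\phi$ on $\A_K^p\times\Z_p^\times$, consider the finite sum
\[
J(\phi)=\sum_{x\in\Z_{(p)}^\times}\int_{\A^p}\phi(x(e_1+ye_2),x)\,\be(y)\,dy.
\]
It is invariant under scaling the argument of $\phi$ by $\Z_{(p)}^\times$.

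Up to a monomial, ${}_c\theta_{E'}(w)$ equals $\gamma(w)^{c^2}/\gamma(w^c)$, where $\gamma(w)=\prod_{n\geq0}(1-\bq^{np^s}w)\prod_{n\geq1}(1-\bq^{np^s}w^{-1})$ \cite[Prop.~1.3]{Ka}. Let $w=\bq^{x_0}\be(y_0)$ with $x_0\in\Z_{(p)}^\times$, and let $\phi$ be the characteristic function of the corresponding coset of $\mathfrak e\times p^s\Z_p$. The term of $J(\phi)$ indexed by $x$ is $|x|\,\be(y_0)^{1/x}$ if $x\equiv x_0\bmod p^s\Z$ and $1/x\in\Z$, and is zero otherwise. By \eqref{coef}, $\bc(\gamma(w))=J(\phi)$.

Let $h\in\alpha_\ell^\Z B_0$, and let $\phi_h$ be the characteristic function of $h(1+\hat\ff\times p^s\Z_p)$. Choose $N'$ prime to $cp$ with $N'\mathfrak e\subset h\hat\ff$; the index is prime to $c$. By norm compatibility, $\vartheta(hx')$ is the product of the values of ${}_c\theta_{E'}$ at the points corresponding to the cosets of $\mathfrak e\times p^s\Z_p$ in $N'^{-1}h(1+\hat\ff\times p^s\Z_p)$. Hence
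\[
\bc(\vartheta(hx'))=c^2J(\phi_h)-J(\phi_{h\langle c\rangle}),
\]
where $\langle c\rangle\in B_0$ is equal to $c$ at $S$ and to $1$ elsewhere.

We have $\psi(\langle c\rangle)^{-1}=\omega_K(c)c$, so summing over $h\in\mathcal R$ produces the factor $\kappa_c$. Since $\mathcal R\cup-\mathcal R$ represents $B_0/U_\infty$, we may replace the sum over $h\in\mathcal R$ and all $x$ by the sum over $h\in B_0/U_\infty$ and positive $x$. We get
\[
\bc(\nabla^{m+1}u(x'))\equiv\kappa_c\sum_{0<x\in\Z_{(p)}^\times}\psi_p(x)\prod_{q\neq p}\int_{\Q_q}\Phi_q(x(e_1+ye_2))\,\be_q(y)\,dy\bmod\varpi^m.
\]
Finally $\psi_p(x)=\prod_{q\neq p}\psi_q(x)^{-1}$, and the function $\psi_q(x)^{-1}\Phi_q(x\,\cdot)$ depends only on $\ord_q(x)$. So the sum factors as claimed.
\end{proof}

\subsection{Local integrals}
\begin{proof}[Proof of Theorem~\ref{mu}]
We choose the basis prime by prime so that $\ord_\varpi\prod_qI_q\le\mu(\varphi)$. By the definition of $m$, this contradicts Lemmas~\ref{tate} and~\ref{euler}.

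Let $q\neq\ell$ not lie below $S$, and take a basis of $O_q$. The first coordinate forces $j\geq0$, and the integral vanishes for $j>0$. So $I_q=1$.

For $q=\ell$, take for $e_1$ and $e_2$ the idempotents at $\mathfrak l$ and $\bar{\mathfrak l}$. The term $\mathbf 1_{\alpha^iO_\ell}$ requires $i\cdot\ord_{\mathfrak l}(\alpha)\le j\le0$. So only $i=j=0$ contributes, and $I_\ell=\pm1$.

Let $q$ be split and below $S$. Then $\psi_q=(\psi_1,\psi_2)$ with $\psi_2$ ramified, say of conductor $q^f$. Take $e_1=(1,0)$ and $e_2=(0,q^f)$. Only $j=0$ contributes, and $I_q$ is the Gauss sum of $\psi_2$. It divides $q^f$, so it is a unit.

Let $q$ be non-split and below $S$. The sets $q^{-j}B_q$ partition $K_q^\times$, so
\[
I_q(e_1,e_2)=\int_{q^{-M}\Z_q}f(y)\,\be_q(y)\,dy\quad(M\gg0),\qquad\text{where }f(y)=\psi_q(e_1+ye_2).
\]
Suppose that $\varpi^{\mu_q+1}$ divides $I_q(e_1,e_2)$ for every basis of $K_q$. The function $f(y+1)-f(y)$ is locally constant with compact support. Its Fourier transform at $\beta\neq0$ is
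\[
(\be_q(-\beta)-1)\,|\beta|_q^{-1}\,I_q(e_1,\beta^{-1}e_2)\equiv0\bmod\varpi^{\mu_q+1}.
\]
By local constancy the transform also vanishes modulo $\varpi^{\mu_q+1}$ at $\beta=0$. Since $q$ is a unit, Fourier inversion gives $\psi_q(e_1+e_2)\equiv\psi_q(e_1)$ for every basis. Thus $\psi_q$ takes congruent values at any two linearly independent vectors. So $\psi_q\equiv1\bmod\varpi^{\mu_q+1}$, contrary to the definition of $\mu_q$. Hence $\ord_\varpi I_q\le\mu_q$ for some basis.
\end{proof}

\section{Signed main conjectures}\label{s:mc}
We descend the two-variable main conjecture to the anticyclotomic line, and then prove Theorem~\ref{main} and Corollary~\ref{sha}.

\subsection{Two-variable elliptic unit main conjecture}
Let $\Lambda_2$ be the Iwasawa algebra over $\CO$ of the $\Z_p^2$-extension of $K$. Define $\Psi_2$ and $\bT_2$ over $\Lambda_2$ as in \S\ref{setup}. Let $\fg$ be a multiple of $\ff$ prime to $cp$, and $\Sigma$ the set of primes dividing $\fp\fg$. Let ${}_cz_2\in\rH^1(G_\Sigma,\bT_2)$ be the class of \S\ref{units} for the modulus $\fg p^\infty$.

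\begin{thm}[Johnson-Leung--Kings]\label{JLK}
The module $\rH^1(G_\Sigma,\bT_2)$ has rank one, $\rH^2(G_\Sigma,\bT_2)$ is torsion, and
\[
\Ch\bigl(\rH^1(G_\Sigma,\bT_2)/\Lambda_2\,{}_cz_2\bigr)=(c^2-\Psi_2(\sigma_c))\,\Ch\bigl(\rH^2(G_\Sigma,\bT_2)\bigr).
\]
\end{thm}
This is \cite[Thm.~5.2]{JLK}, which holds for every $p$; see \cite[\S4]{BF} for the comparison with Kato's normalisation. It is stated there for characters of finite order and for $\fg=\ff$. Our $\psi$ is the product of such a character and a character of the $\Z_p^2$-extension, and twisting by the latter is an automorphism of $\Lambda_2$. Removing the primes dividing $\ff$ from $\mathrm{Spec}\,\CO_K[1/p]$ changes the cohomology only by pseudo-null modules. Adding a new prime $\mathfrak q$ to $\fg$ leaves $\rH^1$ unchanged, and multiplies both ${}_cz_2$ and $\Ch(\rH^2)$ by $1-\Psi_2(\sigma_{\mathfrak q})^{-1}$.

\subsection{Anticyclotomic descent}
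Let $X_\str$ be the dual of the group of classes in $\rH^1(G_S,\bW)$ which vanish at all primes of $S$. Poitou--Tate duality gives exact sequences
\begin{gather}
0\to X_\str\to\rH^2(G_S,\bT)\to\bigoplus_{v\in S}\rH^2(K_v,\bT)\to\rH^0(K,\bW)^\vee\to0,\label{PT1}\\
\sS\to\bH/\bH_\pm\to X_\pm\to X_\str\to0.\label{PT2}
\end{gather}
The group $\rH^0(K,\bW)^\vee$ is finite, being a quotient of $\rH^2(K_p,\bT)$.

\begin{prop}\label{descent}
The module $\sS$ has rank one, $\rH^2(G_S,\bT)$ is torsion, $z$ lies in $\sS^{**}$, and
\[
\Ch(\sS^{**}/\Lambda z)=\Ch(\rH^2(G_S,\bT))=\varpi^{\mu(\varphi)}\,\Ch(X_\str).
\]
\end{prop}
\begin{proof}
Take $\fg=\ff$. Let $D$ be the cone of the map $\Lambda_2[-1]\to R\Gamma(G_S,\bT_2)$ given by ${}_cz_2$. It is a perfect complex with torsion cohomology. The kernel $\mathfrak I$ of $\Lambda_2\to\Lambda$ is a principal prime ideal. Since $\rH^0(K,\bT)=0$, the module $\rH^1(G_S,\bT_2)$ has no $\mathfrak I$-torsion. The image ${}_cz$ of ${}_cz_2$ in $\sS$ is non-torsion, by Theorem~\ref{mu} and Lemma~\ref{loccoh}. So ${}_cz_2$ generates $\rH^1(G_S,\bT_2)_{\mathfrak I}$, and $D_{\mathfrak I}$ is acyclic by Theorem~\ref{JLK}.

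Hence $D\otimes^{\mathbf L}\Lambda$, which is the cone of the map $\Lambda[-1]\to R\Gamma(G_S,\bT)$ given by ${}_cz$, has torsion cohomology. The alternating product of characteristic ideals commutes with such a base change \cite[Thm.~3]{KnM}. Therefore $\Ch(\sS/\Lambda\,{}_cz)=\kappa_c\Ch(\rH^2(G_S,\bT))$. As $\sS$ has finite index in $\sS^{**}\cong\Lambda$, this gives $z\in\sS^{**}$ and the first equality. The second follows from \eqref{PT1} and Lemma~\ref{loccoh}(1).
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The module $\sS$ is torsion-free of rank one, and $\loc_p({}_cz)$ is a non-zero element of the saturated submodule $\bH_\eps$. So $\loc_p$ embeds $\sS$ in $\bH_\eps$. Put $\mathfrak d=\Ch(\bH_\eps/\loc_p\sS)$. By the definition of $\sL_p(\varphi)$,
\begin{equation}\label{e1}
(\sL_p(\varphi))=\mathfrak d\cdot\Ch(\sS^{**}/\Lambda z).
\end{equation}
By Proposition~\ref{decomp} and \eqref{PT2}, the module $X_{-\eps}$ is torsion and
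\begin{equation}\label{e2}
\Ch(X_{-\eps})=\mathfrak d\cdot\Ch(X_\str).
\end{equation}
Together with Proposition~\ref{descent}, these prove (1).

For the other sign, \eqref{PT2} becomes $0\to\bH/\bH_\eps\to X_\eps\to X_\str\to0$. So $X_\eps$ has rank one. Let $C$ be a perfect complex representing $R\Gamma(G_S,\bT)$. Self-duality gives $\Ind\,\bW\cong\Ind\,\bT\otimes_\Lambda\Lambda^\vee$, so that
\[
\mathcal Y:=\rH^1(G_S,\bW)^\vee=\rH^{-1}(\Hom_\Lambda(C,\Lambda)).
\]
Now localise at a height one prime. The universal coefficient theorem gives $\mathcal Y/\mathcal Y_\tor=\Hom_\Lambda(\sS,\Lambda)$. Under this identification, the map $\bH\to\mathcal Y$ dual to localisation sends $x$ to $(x,\loc_p(\cdot))$. Since $X_\eps$ is a rank one quotient of $\mathcal Y$, we have $X_\eps/X_{\eps,\tor}=\Hom_\Lambda(\sS,\Lambda)$.

The pairing identifies the localisation of $\bH/\bH_\eps$ with the dual of that of $\bH_\eps$. Thus $\bH/\bH_\eps\to X_\eps/X_{\eps,\tor}$ is the transpose of $\sS\to\bH_\eps$ at every height one prime. Its cokernel has characteristic ideal $\mathfrak d$, and so
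\begin{equation}\label{e3}
\Ch(X_\str)=\mathfrak d\cdot\Ch(X_{\eps,\tor}).
\end{equation}
By \eqref{e2} and \eqref{e3}, $\Ch(X_{-\eps})\Ch(X_{\eps,\tor})=\Ch(X_\str)^2$. Multiplying by $\varpi^{2\mu(\varphi)}$ gives (2).

Theorem~\ref{mu} shows that $\varpi^{\mu(\varphi)+1}$ does not divide $\sL_p(\varphi)$. By (1), the $\mu$-invariant of $\sL_p(\varphi)$ is $\mu(\varphi)$, and that of $X_{-\eps}$ is zero. By \eqref{e2} and \eqref{e3}, the $\mu$-invariants of $X_\str$ and $X_{\eps,\tor}$ vanish too. This proves (3).\qed

\subsection{Proof of Corollary~\ref{sha}}
We may discard finitely many $\chi$. Let $\gamma$ be a generator of $\Gamma$, and write $M_\chi=M\otimes_{\Lambda,\chi}\CO_\chi$. If the $\Lambda$-module $M$ is finitely generated over $\CO$, then $M_\chi$ has bounded order. Indeed, $M$ is a quotient of $(\Lambda/f)^d$ for a distinguished polynomial $f$. For $\chi$ of large order, $\chi(f)$ has the valuation of $(\chi(\gamma)-1)^{\deg f}$, and $\CO_\chi/(\chi(\gamma)-1)$ has order at most $p^{[\CO:\Z_p]}$.

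Let $\chi\in\Xi^\mp$. Classes in $\Sel(K,W_\chi)$ vanish at the primes dividing $\ff$ and are orthogonal to $\chi(\bH_\pm)$. Extend scalars to $\CO_\chi$, so that $W_\chi$ is the kernel of $\gamma-\chi(\gamma)$ on $\bW$. We obtain a map $(X_\pm)_\chi\to\Sel(K,W_\chi)^\vee$. Its cokernel has order at most that of $(\rH^0(K,\bW)^\vee)_\chi$, which is bounded.

If $\eps(\varphi\chi)=1$, the source is $(X_{-\eps})_\chi$, which has bounded order by Theorem~\ref{main}(3). If $\eps(\varphi\chi)=-1$, the source is $(X_\eps)_\chi$. There is an exact sequence $0\to X_{\eps,\tor}\to X_\eps\to\Lambda\to M\to0$ with $M$ finite, and $\mathrm{Tor}_1^\Lambda(M,\CO_\chi)$ has the same order as $M_\chi$. So $(X_\eps)_\chi$ has rank one and bounded torsion. The target has rank at least one, by self-duality and because $\chi(z)$ is a non-zero Selmer class by \eqref{erl}. So the kernel of the map is torsion, and the torsion of the target is bounded.\qed

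\section{Equivariant main conjecture}\label{s:eq}
We keep the setting of \S\ref{eqsetup}. Following the method of Burns and Greither \cite{BG}, as in \cite{JLK}, we use the vanishing of $\mu$ to glue the main conjectures for the individual characters.

\begin{proof}[Proof of Theorem~\ref{equiv}]
We may enlarge $\CO$. Choose a splitting $\Gal(F/K)=\Gamma\times G$ with $G$ finite. As $p$ is odd, the compositum of $F$ with the $\Z_p^2$-extension has Iwasawa algebra $\tilde\Lambda=\Lambda_2[G]$. Let $\tilde\bT$ and $\tilde z$ be the corresponding representation and elliptic unit class. Since $\mu_p\not\subset K$, we can choose $c$ so that $\kappa_c$ is a unit. Thus $\tilde z\in\rH^1(G_\Sigma,\tilde\bT)$.

Each residual character of $\tilde\bT$ is non-trivial on $G_{K_p}$, since its product with its conjugate is the mod $p$ cyclotomic character. So $R\Gamma(G_\Sigma,\tilde\bT)$ is represented by a map $M:\tilde\Lambda^{d+1}\to\tilde\Lambda^d$ in degrees $1$ and $2$. Let $y\in\ker M$ be the vector of signed maximal minors of $M$. We claim that $\tilde z$ is a unit multiple of $y$.

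For a character $\xi$ of $G$, the greatest common divisor of the entries of $\xi(y)$ generates the characteristic ideal of $\mathrm{coker}\,\xi(M)$. Theorem~\ref{JLK} for $\varphi\xi$ therefore says that $\xi(\tilde z)\in\Lambda_2^\times\,\xi(y)$. So $\tilde z=fy$, where $f\in\Lambda_2[1/p][G]$ and each $\xi(f)$ is a unit of $\Lambda_2$.

We next show that $\xi(y)\not\equiv0\bmod\varpi$. This means that $\mathrm{coker}\,\xi(M)/\varpi$ is torsion over $\Lambda_2/\varpi$, a condition which depends only on $\psi\xi\bmod\varpi$. For non-split $q\neq p$, the $p$-primary part of $\psi\xi|_{O_q^\times}$ is trivial on $\Z_q^\times$. As $p\nmid\#\CO_K^\times$, the product of these parts extends to a ring class character of $p$-power order, unramified at the other primes. Dividing $\varphi\xi$ by it gives a congruent character $\varphi'$ with $\mu(\varphi')=0$.

By Theorem~\ref{main} and Proposition~\ref{descent}, the anticyclotomic $\rH^2$ of $\varphi'$ is finite modulo $\varpi$. By Nakayama's lemma, its two-variable $\rH^2$ modulo $\varpi$ is torsion over $\Lambda_2/\varpi$. Enlarging the set of primes to $\Sigma$ only adds Euler factors, which are prime to $\varpi$ in $\Lambda_2$. This proves that $\xi(y)\not\equiv0\bmod\varpi$.

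So the entries of $y$ generate the unit ideal of $(\Lambda_2)_{(\varpi)}[G]$. Hence $f$ lies in $(\Lambda_2)_{(\varpi)}[G]\cap\Lambda_2[1/p][G]=\tilde\Lambda$. It is a unit because every $\xi(f)$ is. This proves the claim.

Now specialise to $\Lambda_F$. Localisation at $\fp$ is represented by a map $(l_+,l_-):\Lambda_F^{d+1}\to\Lambda_Fv_+\oplus\Lambda_Fv_-$. By self-duality, the cohomology of $\bW_F$ is computed by tensoring these complexes with $\Lambda_F^\vee$, and the orthogonal complement of $v_\mp$ is $v_\mp\otimes\Lambda_F^\vee$. So $\mathfrak X_\mp$ is presented by the transpose of the square matrix obtained by adjoining the row $l_\pm$ to $M$. Up to sign its determinant is $l_\pm(y)$, which is a unit multiple of $\sL_\pm$ by the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{curves}]
For $v\mid\ff$, the restriction of $\psi$ to the inertia group at $v$ is non-trivial with values in $\CO_K^\times$. So it has order prime to $p$. Hence $\mu(\varphi)=0$ and $\rH^1(K_v,\bW)=0$. For $F=K_\infty$ and $\fg=\ff$ we have $\Lambda v_\pm=\bH_\pm$, so $X_{-\eps}=\mathfrak X_{-\eps}$. This torsion module has a square presentation, and thus no non-zero finite submodule. The corollary now follows from Theorem~\ref{main}.
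\end{proof}

\begin{thebibliography}{BKNO2}
\bibitem[AH]{AH} A. Agboola and B. Howard, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves II}, Math. Res. Lett. \textbf{12} (2005).
\bibitem[BG]{BG} D. Burns and C. Greither, \emph{On the equivariant Tamagawa number conjecture for Tate motives}, Invent. Math. \textbf{153} (2003).
\bibitem[BF]{BF} A. Burungale and M. Flach, \emph{The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication}, Camb. J. Math. \textbf{12} (2024), arXiv:2206.09874.
\bibitem[BHKO]{BHKO} A. Burungale, W. He, S. Kobayashi and K. Ota, \emph{Hecke $L$-values, definite Shimura sets and mod $\ell$ non-vanishing}, arXiv:2408.13932.
\bibitem[BK]{BK} A. Burungale and Y. Kezuka, \emph{Rubin's conjecture at the prime $2$}, arXiv:2612.05177.
\bibitem[BKNO1]{BKNO1} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, \emph{A local sign decomposition for symplectic self-dual Galois representations of rank two}, arXiv:2508.17776.
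\bibitem[BKNO2]{BKNO2} A. Burungale, S. Kobayashi, K. Nakamura and K. Ota, \emph{Anticyclotomic Iwasawa theory of CM elliptic curves at ramified primes}, arXiv:2608.06879.
\bibitem[BKO]{BKO} A. Burungale, S. Kobayashi and K. Ota, \emph{Rubin's conjecture on local units in the anticyclotomic tower at inert primes}, Ann. of Math. \textbf{194} (2021).
\bibitem[De]{De} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. \textbf{349}, 1973.
\bibitem[Ed]{Ed} B. Edixhoven, \emph{Special points on products of modular curves}, Duke Math. J. \textbf{126} (2005).
\bibitem[Fi]{Fi} T. Finis, \emph{The $\mu$-invariant of anticyclotomic $L$-functions of imaginary quadratic fields}, J. reine angew. Math. \textbf{596} (2006).
\bibitem[FH]{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. \textbf{142} (1995).
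\bibitem[FQ]{FQ} A. Fr\"ohlich and J. Queyrut, \emph{On the functional equation of the Artin $L$-function for characters of real representations}, Invent. Math. \textbf{20} (1973).
\bibitem[Gr]{Gr} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent. Math. \textbf{84} (1986).
\bibitem[Hi]{Hi} H. Hida, \emph{The Iwasawa $\mu$-invariant of $p$-adic Hecke $L$-functions}, Ann. of Math. \textbf{172} (2010).
\bibitem[Hs]{Hs} M.-L. Hsieh, \emph{On the $\mu$-invariant of anticyclotomic $p$-adic $L$-functions for CM fields}, J. reine angew. Math. \textbf{688} (2014).
\bibitem[Ig]{Ig} J. Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan \textbf{20} (1968).
\bibitem[JLK]{JLK} J. Johnson-Leung and G. Kings, \emph{On the equivariant main conjecture for imaginary quadratic fields}, J. reine angew. Math. \textbf{653} (2011), arXiv:0804.2828.
\bibitem[Ka]{Ka} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).
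\bibitem[KM]{KM} N. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic curves}, Ann. of Math. Studies \textbf{108}, 1985.
\bibitem[KnM]{KnM} F. Knudsen and D. Mumford, \emph{The projectivity of the moduli space of stable curves I}, Math. Scand. \textbf{39} (1976).
\bibitem[MB]{MB} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes}, Ast\'erisque \textbf{129} (1985).
\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).
\bibitem[PR]{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. \textbf{25} (2012).
\bibitem[Ru1]{Ru1} K. Rubin, \emph{Local units, elliptic units, Heegner points and elliptic curves}, Invent. Math. \textbf{88} (1987).
\bibitem[Ru2]{Ru2} K. Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. \textbf{103} (1991).
\bibitem[Se]{Se} J.-P. Serre, \emph{Algebraic groups and class fields}, Grad. Texts in Math. \textbf{117}, 1988.
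\bibitem[Sh]{Sh} G. Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton University Press, 1971.
\bibitem[Si]{Si} W. Sinnott, \emph{On the $\mu$-invariant of the $\Gamma$-transform of a rational function}, Invent. Math. \textbf{75} (1984).
\end{thebibliography}

\end{document}
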